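\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rema}[thm]{Remark}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SmPr}{\mathbf{SmPr}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\oU}{\overline{U}}
\newcommand{\oQ}{\overline{Q}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Weak Lefschetz theorems and universal homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

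\begin{abstract}
We prove that, in characteristic $p>0$, every functor on smooth projective varieties which satisfies the weak Lefschetz theorem is invariant under universal homeomorphisms. Hence no integral $p$-adic cohomology theory satisfies that theorem. For crystalline cohomology we obtain counterexamples in all dimensions and all positive degrees. We also determine which maps of Albanese varieties come from hyperplane sections.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The weak Lefschetz theorem compares a smooth projective variety $X$ with a smooth hyperplane section $D$. It says that $H^i(X)\to H^i(D)$ is bijective for $i\le \dim X-2$ and injective for $i=\dim X-1$. For Betti and $\ell$-adic cohomology, this holds with integral and with finite coefficients. Over an algebraically closed field $k$ of characteristic $p>0$, the prime $p$ is covered by crystalline cohomology, which has coefficients in $W=W(k)$ and reduces modulo $p$ to de Rham cohomology. There the theorem holds after inverting $p$ (see \cite{KM74}). Integrally, one has the following result of Berthelot.

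\begin{thm}[\cite{Ber73}]\label{thm:berthelot}
Let $X\subset\PP^M_k$ be a smooth projective variety. Then there is an integer $r_0$ such that the weak Lefschetz theorem holds, in $H^*_{\crys}(-/W)$ and in $H^*_{\dR}(-/k)$, for all smooth hypersurface sections of $X$ of degree at least $r_0$.
\end{thm}

Theorems of the same shape are known for fundamental group schemes \cite{BH07}, \cite{Lan11} and for flat cohomology \cite{CZ22}. The condition on the degree can be dropped when Kodaira--Akizuki--Nakano vanishing holds \cite[\S 5]{ABM21}. Some condition is needed. Indeed, if $H^1(X,\OO(-D))\neq0$ for an ample divisor $D$, which can happen by \cite{Ray78}, then a non-trivial $\alpha_p$-torsor on $X$ becomes trivial on $D$ (cf.\ \cite[\S 10]{Lan11}). This also gives a kernel on $H^1_{\dR}$.

Such examples come from the nilpotent part of $H^1(X,\OO)$. They leave open whether the crystalline theorem holds modulo torsion, and whether some other integral $p$-adic theory satisfies the weak Lefschetz theorem. We answer both questions in the negative. The obstruction applies to all functors at once.

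A \emph{hyperplane pair} $(X,D)$ consists of a smooth projective variety $X$ of dimension at least $2$ and a smooth very ample divisor $D\subset X$. Let $\Phi$ be a contravariant functor from smooth projective $k$-varieties to sets. We call $\Phi$ \emph{Lefschetz} (resp.\ \emph{Lefschetz-injective}) if there is an integer $n_0$ such that $\Phi(X)\to\Phi(D)$ is bijective (resp.\ injective) for every hyperplane pair with $\dim X\ge n_0$.

\begin{thm}\label{thm:main}
Suppose that $\Phi$ is Lefschetz (resp.\ Lefschetz-injective). Then, for every universal homeomorphism $f:Y\to Z$ of smooth projective varieties, the map
\[
f^*:\Phi(Z)\to\Phi(Y)
\]
is bijective (resp.\ injective).
\end{thm}

No descent, finiteness or transfer structure is required of $\Phi$. Applying the theorem to Frobenius, we obtain the following.

\begin{cor}\label{cor:nogo}
Let $\Phi$ be a Lefschetz functor with values in abelian groups, and let $c_1:\Pic\to\Phi$ be a natural homomorphism. Then every class $c_1(L)$ is divisible by $p$.

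In particular, let $\Lambda$ be a ring in which $p$ is not invertible. Then no cohomology theory with first Chern classes for which $H^2(\PP^1)$ is the free $\Lambda$-module on $c_1(\OO(1))$ satisfies the weak Lefschetz theorem.
\end{cor}

For crystalline cohomology we can prescribe the dimension, and the failure is visible modulo torsion.

\begin{thm}\label{thm:crys}
For all $n\ge2$ and $e\ge1$ there is a hyperplane pair $(X,D)$ with $\dim X=n$ such that the following hold for every $i$ with $1\le i\le n-1$.
\begin{enumerate}
\item The map $H^i_{\dR}(X)\to H^i_{\dR}(D)$ is not injective.
\item The cokernel of $H^i_{\crys}(X)/\tors\to H^i_{\crys}(D)/\tors$ contains an element of order $p^e$.
\end{enumerate}
\end{thm}

Dually, the logarithmic de Rham cohomology of the affine variety $X\setminus D$ violates Artin vanishing.

\begin{cor}\label{cor:artin}
For this pair, $\HH^j(X,\Omega^\bullet_X(\log D))\neq0$ whenever $n<j<2n$.
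\end{cor}

In degree one we obtain a complete answer. By a theorem of Chow, the generic hyperplane section of a variety of dimension at least $3$ induces a purely inseparable isogeny on Albanese varieties \cite{Cho55}, \cite[VIII, \S 2]{Lang59}. For smooth hyperplane sections, this is the only constraint.

\begin{thm}\label{thm:alb}
Let $n\ge3$. A homomorphism of abelian varieties over $k$ is isomorphic to $\Alb(D)\to\Alb(X)$ for some hyperplane pair $(X,D)$ with $\dim X=n$ if and only if it is a purely inseparable isogeny.
\end{thm}

The divisors above are particular members of their linear systems. Our last result shows that choosing $D$ general does not restore the de Rham theorem. It also shows that the integer $r_0$ in Theorem \ref{thm:berthelot} cannot be bounded in terms of $p$, $\dim X$ and $M$.

\begin{thm}\label{thm:all}
For all $n\ge2$ and $r\ge1$ there is a smooth projective variety $X\subset\PP^{2n+1}$ of dimension $n$ with the following property. For every smooth divisor $D\subset X$ cut out by a hypersurface of degree at most $r$, and for every $1\le i\le n-1$, the map $H^i_{\dR}(X)\to H^i_{\dR}(D)$ is not injective.
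\end{thm}

The idea is to make a hyperplane section imitate a given universal homeomorphism $f:Y\to Z$. After collecting the classical Lefschetz theorems that we need (\S\ref{sec:review}), we modify the groupoid $Y\times_ZY\times\PP^M$ by allowing functions to have poles along a hyperplane $H$, of order bounded by their order of vanishing on the diagonal (\S\ref{sec:degeneration}). The quotient maps to $Z$, and over $H$ this map factors through $Y$. We then cut the quotient down until it embeds in $\PP^M$ (\S\ref{sec:approx}). Theorem \ref{thm:main} is deduced in \S\ref{sec:invariance}, and the other results in \S\ref{sec:applications}.

Several ingredients are borrowed. The modified groupoid is a deformation to the normal cone, of the kind used by Simpson \cite{Sim97} for the Hodge filtration. Replacing a non-free quotient by a smooth projective variety is the method of Godeaux and Serre \cite{Ser58}. It has been applied to infinitesimal and to degenerating group schemes in \cite[\S 2]{BMS18}, \cite{ABM21} and \cite{CZ22}. Theorem \ref{thm:all} uses the abelian schemes of Moret-Bailly \cite{MB81}.

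\subsection*{Notation and Convention}

The field $k$ is algebraically closed of characteristic $p>0$, and $\ell\ne p$ is a prime. A variety is an integral separated $k$-scheme of finite type, and $\SmPr$ is the category of smooth projective varieties and $k$-morphisms. We denote the relative Frobenius by $F:T\to T^{(p)}$. Crystalline cohomology is taken over $W$, and de Rham cohomology over $k$. The degree of the Hodge cohomology group $H^b(T,\Omega^a_T)$ is $a+b$. We put $b_1(T)=\dim H^1(T,\QQ_\ell)$, which equals $2\dim\Alb(T)$ for $T\in\SmPr$. For a vector bundle $E$, the scheme $\PP(E)$ parametrises lines in $E$.

\section{Review of Lefschetz theorems}\label{sec:review}

The three lemmas of this section are well known. We include the short proofs, because we need the precise ranges of degrees. The first lemma contains Theorem \ref{thm:berthelot}.

\begin{lemma}\label{lem:large}
Let $T\in\SmPr$ have dimension $t\ge2$, and let $A$ be an ample line bundle on $T$. For $r\gg0$ and every smooth $T'\in|A^r|$, the restriction maps from $T$ to $T'$ on Hodge, de Rham and crystalline cohomology are bijective in degrees $\le t-2$ and injective in degree $t-1$.
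\end{lemma}

\begin{proof}
By Serre vanishing and duality, for $r\gg0$ we have $H^b(T,\Omega^a_T(-jT'))=0$ for all $a$, all $b<t$ and all $j\ge1$. Put $K^a=\ker(\Omega^a_T\to\Omega^a_{T'})$. Then $K^0=\OO(-T')$, and for $a\ge1$ there are exact sequences
\begin{gather*}
0\to\Omega^a_T(-T')\to K^a\to\Omega^{a-1}_{T'}(-T')\to0,\\
0\to K^{a-1}(-T')\to\Omega^{a-1}_T(-T')\to\Omega^{a-1}_{T'}(-T')\to0.
\end{gather*}
Induction on $a$ gives $H^b(T,K^a(-jT'))=0$ for $a+b<t$ and $j\ge0$. The case $j=0$ is the claim for Hodge cohomology. It implies $\HH^i(T,K^\bullet)=0$ for $i<t$, which is the claim for de Rham cohomology. Finally, the fibre $C$ of $R\Gamma_{\crys}(T)\to R\Gamma_{\crys}(T')$ is a perfect complex of $W$-modules with $C\otimes^L_Wk\simeq R\Gamma(T,K^\bullet)$. So $H^i(C)=0$ for $i<t$ by Nakayama's lemma.
\end{proof}

\begin{lemma}\label{lem:etale}
Let $T\in\SmPr$ have dimension $c+N$, and let $T'\subset T$ be the common zero locus of $c$ sections of an ample line bundle. Then $H^i(T,\QQ_\ell)\to H^i(T',\QQ_\ell)$ is bijective for $i<N$.
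\end{lemma}

\begin{proof}
The complement $T\setminus T'$ is a union of $c$ affine open subsets. By Artin vanishing \cite[XIV, 3.2]{SGA4}, its cohomology vanishes in degrees $\ge 2c+N$. Since it is smooth, Poincar\'e duality gives $H^i_c(T\setminus T',\QQ_\ell)=0$ for $i\le N$.
\end{proof}

\begin{lemma}\label{lem:alb}
If $(X,D)$ is a hyperplane pair with $\dim X\ge3$, then $\Alb(D)\to\Alb(X)$ is a purely inseparable isogeny.
\end{lemma}

\begin{proof}
We have $\pi_1(D)\cong\pi_1(X)$ by \cite[XII, 3.5]{SGA2}. For $T\in\SmPr$, the quotient of $\pi_1(T)^{\mathrm{ab}}$ by its torsion subgroup is $\varprojlim_m\Alb(T)(k)[m]$, where $m$ runs over all positive integers \cite[Lemma 5]{KL81}. Thus $\Alb(D)\to\Alb(X)$ induces an isomorphism on these Tate modules. So it is an isogeny whose kernel has only one $k$-point.
\end{proof}

\section{Degeneration of a universal homeomorphism}\label{sec:degeneration}

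Let $f:Y\to Z$ be a universal homeomorphism in $\SmPr$. It is finite, and it is flat because $Y$ and $Z$ are smooth. Let $q$ be its degree. The ideal $I$ of the diagonal in $Y\times_ZY$ is nilpotent.

\begin{defi}
We say that $f$ is \emph{uniform} if the $\OO_Y$-module $I^a/I^{a+1}$ is locally free for every $a\ge0$.
\end{defi}

\begin{exam}\label{ex:uniform}
The Frobenius $F:Y\to Y^{(p)}$ is uniform. Indeed, a choice of \'etale coordinates identifies $\OO_{Y\times_ZY}$ locally with $\OO_Y[\epsilon_1,\dots,\epsilon_d]/(\epsilon_1^p,\dots,\epsilon_d^p)$, and $I$ with $(\epsilon_1,\dots,\epsilon_d)$. A purely inseparable isogeny of abelian varieties is uniform as well, since in that case $Y\times_ZY\cong Y\times\ker f$.
\end{exam}

For the rest of the section we assume that $f$ is uniform. We fix a projective space $P=\PP^M$ with $M\ge1$, a hyperplane $H\subset P$, and closed points $t_0\in H$ and $t_1\in P\setminus H$. For a $P$-scheme $T$ we write $T_H=T\times_PH$. Our goal is the following statement.

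\begin{prop}\label{prop:Q}
For every integer $N$ there exist a projective variety $\oQ$, a dense open subset $Q\subset\oQ$ and a morphism $(\pi,\lambda):\oQ\to Z\times P$ with the following properties.
\begin{enumerate}
\item There is a universal homeomorphism $\oU\to\oQ$ over $Z\times P$, where $\oU$ is a projective bundle over $Y\times P$.
\item The complement $\oQ\setminus Q$ has codimension greater than $N$.
\item The morphism $\lambda:Q\to P$ is smooth.
\item There is a morphism $\psi:Q_H\to Y$ with $f\circ\psi=\pi|_{Q_H}$.
\item The morphism $\pi:Q\to Z$ has a section $\sigma$ with image in $\lambda^{-1}(t_1)$, and $\psi$ has a section $\tau$ with image in $\lambda^{-1}(t_0)$.
\end{enumerate}
\end{prop}

\subsection{The groupoid}

Put $S=Y\times P$ and $R'=Y\times_ZY\times P$. Then $R'\rightrightarrows S$ is the equivalence relation defined by $S\to Z\times P$. The schemes $R'$ and $S$ have the same underlying space. Let $J=I\OO_{R'}$, and consider the sheaf of algebras
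\[
\mathcal R=\sum_{a\ge0}J^a\otimes_{\OO_P}\OO_P(aH)\ \subset\ \OO_{R'}(*H).
\]
Let $R\to R'$ be its relative spectrum, and let $p_1,p_2:R\to S$ be the two projections.

\begin{lemma}\label{lem:groupoid}
The morphisms $p_1$ and $p_2$ are finite locally free of rank $q$. They are the source and target maps of a groupoid over $Z\times P$, which agrees with $R'$ over $P\setminus H$. The unit section $S\to R$ is defined by a nilpotent ideal. Moreover, the two morphisms $R_H\to Y$ induced by $p_1$ and $p_2$ coincide.
\end{lemma}

\begin{proof}
We work locally, with an equation $s$ of $H$. Regard $\OO_{R'}$ as an $\OO_S$-module through one of the projections. As $f$ is uniform, it has a local basis $e_1,\dots,e_q$, with integers $a_j\ge0$, such that $J^a$ is spanned by the $e_j$ with $a_j\ge a$. Then the elements $s^{-a_j}e_j$ form a basis of $\mathcal R$. This proves the first claim.

For a local section $y$ of $\OO_Y$, put $\delta y=p_2^*y-p_1^*y$. These elements generate $J$, so the elements $\delta y/s$ generate the $\OO_{R'}$-algebra $\mathcal R$. The composition, unit and inverse of $R'$ send $\delta y$ to
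\[
\delta y\otimes1+1\otimes\delta y,\qquad 0,\qquad -\delta y
\]
respectively, and they are $\OO_P$-linear. Hence they extend to $R$. The sheaf $\mathcal R$ and its tensor powers over $\OO_S$ are locally free, so they have no $s$-torsion. The groupoid axioms can therefore be checked after inverting $s$, where $R=R'$.

The ideal of the unit section lies in $J[1/s]$, so it is nilpotent. The last claim holds because $\delta y\in s\mathcal R$.
\end{proof}

\subsection{A free action}

Let $E=p_{1*}\OO_R$, a vector bundle of rank $q$ on $S$. For a point $x:T\to S$, let $R_x=R\times_{p_1,S,x}T$ be the $T$-scheme of arrows with source $x$. Then $x^*E$ is the $\OO_T$-algebra of functions on $R_x$. An arrow $g\in R(T)$ from $x$ to $x'$ defines an isomorphism $R_{x'}\to R_x$, $h\mapsto h\circ g$, and so an isomorphism of algebras $x^*E\to x'^*E$. This is an action of $R$ on $E$.

For $m\ge q$, put $\oU=\PP(E^{\oplus m})$. A $T$-point of $\oU$ over $x$ is given locally on $T$ by a tuple $(v_1,\dots,v_m)$ of sections of $x^*E$, up to a unit. Let $U\subset\oU$ be the open subset where the $v_j$ generate $x^*E$. The $q\times m$ matrices of rank less than $q$ have codimension $m-q+1$, so
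\begin{equation}\label{eq:codim}
\operatorname{codim}(\oU\setminus U)\ge m-q+1 .
\end{equation}
The action of $R$ on $\oU$ defines a finite locally free groupoid
\[
\widetilde R=R\times_{p_1,S}\oU\rightrightarrows\oU .
\]
Its unit section is again defined by a nilpotent ideal. In particular, every open subset of $\oU$ is invariant.

\begin{lemma}\label{lem:free}
The restriction of $\widetilde R$ to $U$ is an equivalence relation.
\end{lemma}

\begin{proof}
Let $u=[v_1:\dots:v_m]\in U(T)$ lie over $x\in S(T)$, and let $g\in R(T)$ be an arrow from $x$ to $x$ which fixes $u$. We must show that $g$ is the identity. Locally on $T$ there is a unit $\mu$ with $gv_j=\mu v_j$ for all $j$. Since the $v_j$ generate $x^*E$, the arrow $g$ acts on $x^*E$ as multiplication by $\mu$. It acts by an algebra automorphism, so $\mu=1$. Thus $h\mapsto h\circ g$ is the identity of $R_x$. Taking for $h$ the identity arrow of $x$ gives the claim.
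\end{proof}

\subsection{End of proof of Proposition \ref{prop:Q}}

Choose a line bundle $A_1$ on $Z$ such that $f_*\OO_Y\otimes A_1$ is globally generated, and a line bundle $A_0$ on $Y$ such that $E|_{Y\times\{t_0\}}\otimes A_0$ is globally generated. Take $m\ge\max(q,q+N)$ so large that each of these two bundles is generated by $m$ sections.

Let $\mathcal B\subset\OO_{\oU}$ be the sheaf of $\widetilde R$-invariant functions. The two pullbacks of a function to $\widetilde R$ differ by a section of a fixed nilpotent ideal. Hence the iterated Frobenius $F^e:\oU\to\oU^{(p^e)}$ is invariant for $e\gg0$. It follows that $F^e_*\mathcal B$ is a coherent subalgebra of $F^e_*\OO_{\oU}$. Let $\oQ$ be its relative spectrum. Then $\oQ$ is a projective variety, and $\oU\to\oQ$ is a universal homeomorphism. The invariant morphism $\oU\to Z\times P$ factors through $\oQ$. This gives $(\pi,\lambda)$ and property (1). Let $Q$ be the image of $U$. Then (2) follows from \eqref{eq:codim}.

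By Lemma \ref{lem:free} and \cite[V, Th\'eor\`eme 4.1]{SGA3}, the morphism $U\to Q$ is finite and faithfully flat, and
\begin{equation}\label{eq:effective}
\widetilde R|_U=U\times_QU .
\end{equation}
Both properties are preserved by base change over $P$. Since $U\to P$ is smooth, so is $Q\to P$ by \cite[17.7.7]{EGA4}. This is (3). By the last claim of Lemma \ref{lem:groupoid}, the projection $U_H\to Y$ is invariant. By \eqref{eq:effective} it descends to a morphism $\psi:Q_H\to Y$, which proves (4).

Over $t_1$, the groupoid $R$ is $Y\times_ZY$, and $E$ is $f^*f_*\OO_Y$ with its canonical descent datum. So the fibre of $Q$ over $t_1$ is the open subset of $\PP((f_*\OO_Y)^{\oplus m})$ formed by the generating tuples. The $m$ generators of $f_*\OO_Y\otimes A_1$ define a section $\sigma$ of it over $Z$. In the same way, the $m$ generators of $E|_{Y\times\{t_0\}}\otimes A_0$ define a section $Y\times\{t_0\}\to U$. Its composite with $U_H\to Q_H$ is a section $\tau$ of $\psi$. This proves (5). \qed

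\section{Approximation by hyperplane sections}\label{sec:approx}

We now turn the variety $Q$ into a hyperplane pair. Theorems \ref{thm:main}, \ref{thm:crys} and \ref{thm:alb} will all follow from the next statement.

\begin{thm}[Approximation]\label{thm:approx}
Let $f:Y\to Z$ be a uniform universal homeomorphism in $\SmPr$, and let $n\ge2$. Then there exist a chain
\[
D\subset X=X_r\subset X_{r-1}\subset\dots\subset X_0
\]
in $\SmPr$ with $\dim X=n$, and morphisms $\pi:X_0\to Z$ and $\psi:D\to Y$, with the following properties.
\begin{enumerate}
\item The pairs $(X_j,X_{j+1})$ and $(X,D)$ are hyperplane pairs.
\item The morphism $\pi$ has a section, and $\pi|_D=f\circ\psi$.
\item We have $b_1(X_0)=b_1(Z)$.
\item The map $H^i_{\crys}(X_0)\to H^i_{\crys}(X)$ is bijective for $i\le n-1$.
\item On Hodge and de Rham cohomology, $(\pi|_X)^*$ is injective in degrees $\le n$, and $\psi^*$ is injective in degrees $\le n-1$.
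\end{enumerate}
\end{thm}

Throughout the proof we put
\[
d=\dim Z,\qquad N=n+2d+1,\qquad M=2N+1,
\]
and we use the objects given by Proposition \ref{prop:Q} for these values of $N$ and $M$. Let $\Sigma=\sigma(Z)\cup\tau(Y)$. It is a disjoint union of two smooth projective varieties of dimension $d$, contained in $Q$ and closed in $\oQ$. Note that $\Sigma\cap Q_H=\tau(Y)$.

\subsection{A complete intersection through the two sections}

We call a closed subscheme of $Q$ \emph{vertical} if it is contained in a scheme-theoretic fibre of $\lambda$.

\begin{prop}\label{prop:X0}
There is a smooth projective subvariety $X_0\subset Q$ of dimension $N$, containing $\Sigma$, such that:
\begin{enumerate}
\item $D_0=X_0\cap Q_H$ is a smooth variety of dimension $N-1$;
\item $X_0\setminus\Sigma$ contains no vertical subscheme of length $2$;
\item $b_1(X_0)=b_1(Z)$.
\end{enumerate}
\end{prop}

\begin{proof}
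Write $\dim Q=c+N$. Let $A$ be very ample on $\oQ$, and choose $a\ge1$ such that $I_\Sigma\otimes A^{a-1}$ is globally generated. Put $V=H^0(\oQ,I_\Sigma\otimes A^a)$. Then $V$ has no base point outside $\Sigma$. It surjects onto the sections of $A^a$ over any subscheme of length $2$ disjoint from $\Sigma$, and over the first infinitesimal neighbourhood of any point outside $\Sigma$. At each point of $\Sigma$ it surjects onto the conormal space of $\Sigma$ in $Q$.

Let $X_0$ be the zero scheme of a general tuple $(g_1,\dots,g_c)\in V^c$. In each of the following five cases, the number of conditions on the tuple exceeds the dimension of the family of bad objects. So none of the cases occurs.
\begin{itemize}
\item \emph{A point of $\oQ\setminus Q$ lies on $X_0$.} This imposes $c$ conditions, and $\dim(\oQ\setminus Q)<c$.
\item \emph{The $g_j$ vanish and have dependent differentials at a point of $Q\setminus\Sigma$.} This imposes $c+N+1$ conditions, and $\dim Q=c+N$.
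\item \emph{The same happens for their restrictions to $Q_H$ at a point of $Q_H\setminus\Sigma$.} This imposes $c+N$ conditions, and $\dim Q_H=c+N-1$.
\item \emph{The differentials on $Q$ are dependent at a point of $\Sigma$, or those on $Q_H$ are dependent at a point of $\tau(Y)$.} The conormal spaces have dimensions $c+N-d$ and $c+N-d-1$. So this imposes at least $N-d$ conditions, and $N-d>d$.
\item \emph{A vertical subscheme of length $2$ of $Q\setminus\Sigma$ lies on $X_0$.} This imposes $2c$ conditions. Since $Q\to P$ is smooth, these subschemes form a family of dimension at most $2\dim Q-M=2c-1$.
\end{itemize}
Thus $X_0$ is projective and contained in $Q$, the schemes $X_0$ and $D_0$ are smooth of dimensions $N$ and $N-1$, and (2) holds.

The preimage of $X_0$ in $\oU$ is the zero locus of $c$ sections of an ample line bundle, and it has the same \'etale cohomology as $X_0$. Since $N\ge3$, Lemma \ref{lem:etale} shows that $X_0$ is connected and that
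\[
b_1(X_0)=b_1(\oU)=b_1(Y)=b_1(Z).
\]
The same lemma, applied to $\oU_H$, shows that $D_0$ is connected.
\end{proof}

\subsection{End of proof of Theorem \ref{thm:approx}}

The divisor $D_0$ need not be ample, since $\lambda$ contracts $\Sigma$. We remove $\Sigma$ by cutting further. Put $r=N-n=2d+1$. Suppose that the smooth projective varieties $D_j\subset X_j$ have been constructed for some $j<r$. Choose a very ample line bundle on $X_j$, so positive that Lemma \ref{lem:large} applies on both $X_j$ and $D_j$. Let $X_{j+1}$ be a general member of its linear system, and put $D_{j+1}=X_{j+1}\cap D_j$. By Bertini's theorem, both are smooth varieties. Moreover, $X_{j+1}$ contains no irreducible component of $\Sigma\cap X_j$.

Put $X=X_r$ and $D=D_r$. As $r>d$, we have $X\cap\Sigma=\varnothing$. By Proposition \ref{prop:X0}(2), each non-empty closed fibre of the proper morphism $\lambda|_X$ is a single reduced point. So $\lambda|_X:X\to P$ is a closed immersion. Since $D$ is the preimage of the hyperplane $H$, it is very ample on $X$. This proves (1).

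We take for $\pi$ and $\psi$ the restrictions of the morphisms of Proposition \ref{prop:Q}. Then (2) holds because $\sigma(Z)\subset X_0$, and (3) is Proposition \ref{prop:X0}(3). Repeated use of Lemma \ref{lem:large} gives (4). It also shows that, on Hodge and de Rham cohomology, restriction from $X_0$ to $X$ is injective in degrees $\le n$, and restriction from $D_0$ to $D$ is injective in degrees $\le n-1$. The morphisms $X_0\to Z$ and $D_0\to Y$ have the sections $\sigma$ and $\tau$, so they induce injections in all degrees. This proves (5). \qed

\section{Topological invariance of Lefschetz functors}\label{sec:invariance}

The proof of the main theorem is now formal.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: injectivity.} Let $\Phi$ be Lefschetz-injective, with bound $n_0$. Suppose first that $f$ is uniform, and apply Theorem \ref{thm:approx} with $n\ge\max(n_0,2)$. In the sequence
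\[
\Phi(Z)\to\Phi(X_0)\to\Phi(X_1)\to\dots\to\Phi(X)\to\Phi(D),
\]
the first map is injective because $\pi$ has a section, and the others are injective by assumption. The composite is $\psi^*\circ f^*$. Hence $f^*$ is injective. By Example \ref{ex:uniform} this applies to Frobenius, and therefore also to its iterates.

Now let $f:Y\to Z$ be any universal homeomorphism in $\SmPr$. Then $k(Y)\subset k(Z)^{1/p^e}$ for some $e$. The normalisations of $Z$ in these two fields are $Y$ and $Z^{(p^{-e})}$. So there is a universal homeomorphism
\begin{equation}\label{eq:h}
h:Z^{(p^{-e})}\to Y\qquad\text{with}\qquad f\circ h=F^e .
\end{equation}
Since $h^*\circ f^*$ is injective, so is $f^*$.

\emph{Step 2: surjectivity.} Let $\Phi$ be Lefschetz. The functor $\Phi'(T)=\Phi(T^{(p)})$ is also Lefschetz, because the Frobenius twist of a hyperplane pair is a hyperplane pair. Frobenius defines a natural transformation $F^*:\Phi'\to\Phi$. Form the pushout of set-valued functors
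\[
\Psi=\Phi\sqcup_{\Phi'}\Phi ,
\]
which is again Lefschetz. An element $a\in\Phi(T)$ has two copies in $\Psi(T)$, and they are equal exactly when $a$ lies in the image of $F^*:\Phi(T^{(p)})\to\Phi(T)$.

Write $T=T'^{(p)}$. For any $a\in\Phi(T)$, the two copies of $a$ have the same image under $F^*:\Psi(T)\to\Psi(T')$, by the definition of $\Psi(T')$. This map is injective by Step 1. So the two copies are equal. Hence $F^*:\Phi(T^{(p)})\to\Phi(T)$ is surjective for all $T$, and thus bijective.

For general $f$, choose $h$ as in \eqref{eq:h}. Then $h^*\circ f^*$ is bijective, and $h^*$ is injective by Step 1. Therefore $f^*$ is bijective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nogo}]
Let $L$ be a line bundle on $T\in\SmPr$. Write $(T,L)=(T'^{(p)},L'^{(p)})$, so that $F^*L=L'^{\otimes p}$. By Theorem \ref{thm:main}, the map $F^*:\Phi(T)\to\Phi(T')$ is bijective. Choose $a$ with $F^*a=c_1(L')$. Then $F^*(pa)=F^*c_1(L)$, and so $c_1(L)=pa$. For the second assertion, take $\Phi=H^2$ and $L=\OO_{\PP^1}(1)$.
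\end{proof}

\begin{rema}
By the Yoneda lemma, Theorem \ref{thm:main} extends to functors with values in any category. In other words, let $n_0$ be arbitrary. Then a functor on $\SmPr$ which inverts the inclusions $D\to X$ of all hyperplane pairs with $\dim X\ge n_0$ inverts all universal homeomorphisms.
\end{rema}

\section{Crystalline cohomology and Albanese varieties}\label{sec:applications}

\subsection{Crystalline and de Rham cohomology}

We apply the approximation theorem to multiplication by a power of $p$ on a supersingular abelian variety.

\begin{proof}[Proof of Theorem \ref{thm:crys}]
Both assertions are preserved by extension of algebraically closed fields, so we may assume $k=\overline\FF_p$. Let $Y=Z$ be the $n$-th power of a supersingular elliptic curve, and let $f$ be multiplication by $p^e$. This is a purely inseparable isogeny, so it is uniform. Take $(X,D)$ as in Theorem \ref{thm:approx}, and write $\pi$ also for $\pi|_X$.

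Let $1\le i\le n-1$. The $W$-module $H^i_{\crys}(Z)=\bigwedge^iH^1_{\crys}(Z)$ is free and non-zero, its reduction modulo $p$ is $H^i_{\dR}(Z)$, and $f^*$ acts on it as $p^{ei}$. So for every $a\in H^i_{\crys}(Z)$ we have
\begin{equation}\label{eq:divisible}
(\pi^*a)|_D=p^{ei}\,\psi^*a .
\end{equation}
In particular, $\pi^*H^i_{\dR}(Z)$ restricts to zero on $D$. It is non-zero by Theorem \ref{thm:approx}(5). This proves (1).

Put $L_X=H^i_{\crys}(X)/\tors$ and $L_D=H^i_{\crys}(D)/\tors$. The map $L_X\to L_D$ is injective. Indeed, its composite with the Gysin map is the cup product with $c_1(\OO(D))$. This is injective on $L_X$ by the crystalline hard Lefschetz theorem \cite[Corollary 1]{KM74}, because $i<n$ and $(X,D)$ is defined over a finite field.

By Theorem \ref{thm:approx}(2) and (4), the map $\pi^*$ makes $H^i_{\crys}(Z)$ a direct summand of $L_X$. Choose $a$ not divisible by $p$. Then $\pi^*a$ is not divisible by $p$ in $L_X$. By \eqref{eq:divisible}, the class of $\psi^*a$ in $L_D/L_X$ has order exactly $p^{ei}$. A suitable multiple of it has order $p^e$, which proves (2).
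\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:artin}]
The residue map gives an exact sequence
\[
H^{j-2}_{\dR}(D)\to H^j_{\dR}(X)\to\HH^j(X,\Omega^\bullet_X(\log D)).
\]
Up to sign, the first map is Poincar\'e dual to restriction in degree $2n-j$. So it is not surjective for $n<j<2n$, by Theorem \ref{thm:crys}(1).
\end{proof}

\subsection{Albanese varieties}

We will use the following observation twice. Let $g:T\to A$ be a morphism from $T\in\SmPr$ to an abelian variety. Suppose that $\Alb(T)\to A$ is a purely inseparable isogeny and that $g^*$ is injective on $H^0(A,\Omega^1)$. Then $\Alb(T)\to A$ is injective on invariant $1$-forms. So it is \'etale, and hence an isomorphism.

\begin{proof}[Proof of Theorem \ref{thm:alb}]
The condition is necessary by Lemma \ref{lem:alb}. Conversely, let $f:Y\to Z$ be a purely inseparable isogeny of abelian varieties, and apply Theorem \ref{thm:approx}.

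By (2) and (3) of that theorem, $\Alb(X_0)\to Z$ is a split surjection between abelian varieties of the same dimension. So it is an isomorphism. By Lemma \ref{lem:alb}, applied along the chain, $\Alb(X)\to Z$ and $\Alb(D)\to Z$ are purely inseparable isogenies. The second one factors as $\Alb(D)\to Y\to Z$, so $\Alb(D)\to Y$ is a purely inseparable isogeny too.

By Theorem \ref{thm:approx}(5), both $X\to Z$ and $D\to Y$ are injective on global $1$-forms. The observation above gives $\Alb(X)\cong Z$ and $\Alb(D)\cong Y$. Since $\pi|_D=f\circ\psi$, these isomorphisms identify $\Alb(D)\to\Alb(X)$ with $f$.
\end{proof}

\subsection{Failure for all sections of bounded degree}

Finally we prove Theorem \ref{thm:all}. Instead of degenerating an infinitesimal group action along one hyperplane, we let the group vary with the point of the projective space, as in \cite{MB81}. For a group scheme $G$, we write $G[F]$ for the kernel of its relative Frobenius.

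\begin{lemma}\label{lem:tangent}
Let $B$ be an abelian variety and $K\subset B[F]$ a subgroup scheme. Then the image of the tangent map of $B/K\to B/B[F]=B^{(p)}$ is $(\Lie K)^{(p)}$.
\end{lemma}

\begin{proof}
The composite $B/K\to B^{(p)}\to B^{(p)}/K^{(p)}$ is the Frobenius of $B/K$. So the image is contained in $\Lie(K^{(p)})=(\Lie K)^{(p)}$. The kernel of the tangent map is $\Lie(B[F]/K)$. A finite group scheme of height one and order $p^a$ has an $a$-dimensional Lie algebra, so this kernel has dimension $\dim B-\dim\Lie K$. Hence the image has dimension $\dim\Lie K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Put $P=\PP^{2n+1}$ and $V=H^0(P,\OO(r))$. Let $C$ be a supersingular elliptic curve, and put $B=C^{\dim V}$. As $C[F]\cong\alpha_p$, we may identify $B[F]$ with the Frobenius kernel of the vector group $V^*$. The line subbundle $\OO(-r)\subset V^*\otimes\OO_P$ then gives a finite flat subgroup scheme $G=\OO(-r)[F]$ of $B\times P$. The quotient
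\[
\mathcal A=(B\times P)/G
\]
is an abelian scheme over $P$, and it is finite over $B^{(p)}\times P$. So $\mathcal A\in\SmPr$. Let $\beta:\mathcal A\to B^{(p)}$ be the projection.

A non-zero $v\in V$ is a linear form on $\Lie B=V^*$. Let $\omega_v$ be the invariant $1$-form on $B^{(p)}$ given by its Frobenius twist. We record two properties of $\beta^*\omega_v$.
\begin{enumerate}
\item[(a)] \emph{Its class in $H^1_{\dR}(\mathcal A)$ is non-zero.} If $x\in P$ and $v(x)\ne0$, then $v$ does not vanish on $\Lie G_x$. By Lemma \ref{lem:tangent}, the form $\beta^*\omega_v$ is non-zero on the fibre $B/G_x$. It is closed, and on a smooth projective variety the closed global $1$-forms inject into $H^1_{\dR}$.
\item[(b)] \emph{It pulls back to zero on any $\mathcal A$-scheme lying over the hypersurface $\{v=0\}$.} Over this hypersurface, $G$ is contained in the constant subgroup scheme $K=(\ker v)[F]$. So $\beta$ factors there through $B/K\to B^{(p)}$, which kills $\omega_v$ by Lemma \ref{lem:tangent}.
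\end{enumerate}

Let $T_0=\mathcal A\times C^n$. Choose a chain $T_0\supset T_1\supset\dots\supset T_c=X$ with $\dim X=n$, in which each $T_{j+1}$ is a general member of a very ample linear system on $T_j$, so positive that Lemma \ref{lem:large} applies. Since $T_0\to P$ is smooth, the subschemes of length $2$ of its fibres form a family of dimension at most
\[
2\dim T_0-\dim P=2c-1 .
\]
Containing a given subscheme of length $2$ imposes two conditions on a very ample linear system. Hence those contained in $T_j$ form a family of dimension at most $2c-1-2j$, and none is contained in $X$. So $X\to P$ is a closed immersion.

Let $D\subset X$ be a smooth divisor cut out by a form $w$ of degree at most $r$. Choose a non-zero multiple $v\in V$ of $w$. For $1\le i\le n-1$, choose $0\ne b\in H^{i-1}_{\dR}(C^n)$. By (a) and the K\"unneth formula, the class $[\beta^*\omega_v]\otimes b\in H^i_{\dR}(T_0)$ is non-zero. Its restriction to $X$ is non-zero by Lemma \ref{lem:large}, and its restriction to $D$ is zero by (b).
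\end{proof}

\end{document}
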